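# Almost periodic and quasi-periodic vortex patches near translating dipoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Franzoi, Hmidi and Montalto constructed time-periodic vortex patches near the translating symmetric dipole of the planar Euler equations, and asked for quasi-periodic ones. We construct real-analytic, reducible invariant tori of every finite dimension near the dipole. We then prove that, for almost every sufficiently large separation, the dipole is a limit of infinite-dimensional invariant tori. These carry vortex patches with analytic boundary whose shape is almost periodic, but not quasi-periodic, in time.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$, and put $e_2=(0,1)$ and $[a,b]=a_1b_2-a_2b_1$. For small $\alpha>0$, consider the vorticity $\mathbf 1_D-\mathbf 1_{D^*}$, where $D$ is close to the unit disc and $D^*$ is its mirror image in the line $x_1=-1/(2\alpha)$. Up to a constant, the stream function is
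$$\psi(x)=\int_D G(x,y)\,dy,\qquad G(x,y)=\frac1{2\pi}\log\frac{|x-y|}{|1+\alpha(x+\bar y)|}.$$
If $X(\theta)$, $\theta\in\mathbb T=\mathbb R/2\pi\mathbb Z$, parametrizes $\partial D$ counterclockwise, put $U(X)=\nabla^\perp\psi\circ X$. Solutions of the contour dynamics equation
$$\partial_t x=U(x)\tag{1.1}$$
give patch solutions of the Euler equations [MB, Ch. 8].

For small $\alpha$ there is a translating dipole $x=X_\alpha(\theta+mt)+ct\,e_2$ [HM, FHM]. Our normalization differs from that of [FHM] by a dilation, a translation and a near-identity change of $\alpha$. We show in Section 3 that the linearized equation at $X_\alpha$ is block-diagonalized by an operator $\Phi_\alpha$, with frequencies
$$\Omega_j(\alpha)=j\,m(\alpha)-\tfrac12+\tfrac14\tbinom{2j}{j}\alpha^{2j}+O_j(\alpha^{2j+1}),\qquad j\ge2. \tag{1.2}$$

**Definition.** Let $S\subset\{2,3,\dots\}$ be finite or infinite, and give $\mathbb T^S$ the product topology. An *invariant torus with modes $S$* consists of a continuous family of real-analytic curves $X(\varphi,\cdot)=\partial D(\varphi)$, $\varphi\in\mathbb T^S$, a rationally independent vector $\omega\in\mathbb R^S$, and real numbers $m,c$, such that:

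* $X(\varphi+\omega t,\theta+mt)+ct\,e_2$ solves (1.1) for every $\varphi$;
* the map $(\varphi,y)\mapsto D(\varphi)+ye_2$ is injective on $\mathbb T^S\times\mathbb R$.

The second condition ensures that every frequency is visible in the shape of the patch.

### Previous results

To my knowledge, the best result near the dipole is [FHM, Theorem 1.2]. For one mode $J\ge2$ and small amplitude, it gives time-periodic solutions of finite Sobolev regularity, for $\alpha$ in a Cantor set of asymptotically full measure. The quasi-periodic problem is posed in [FHM, Remark 1.2(iv)].

Quasi-periodic Euler patches of Sobolev regularity are known near Kirchhoff ellipses [BHM], near annuli [HHR], and near circular patches in a disc [HR]. See also the survey [G].

Infinite-dimensional tori for non-integrable equations without external parameters were obtained for NLS in [BGR]. Later work treats NLS [BP], perturbed mKdV [WY] and generalized Benjamin–Ono equations [H]. The almost periodic Euler flows of [FM] live on $\mathbb T^d$ and are designed so that no small divisors occur. I know of no earlier construction of infinite-dimensional tori of vortex patches.

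### New results

There is an absolute constant $\alpha_0>0$ for which the following two theorems hold. Call a finite set $S\subset\{2,3,\dots\}$ *admissible* if it does not contain both $2$ and $3$.

**Theorem 1 (any finite number of frequencies).** Let $S\neq\emptyset$ be admissible, $a\in(0,\infty)^S$, $0<\kappa<1/10$, and let $I\subset(0,\alpha_0)$ be a compact interval. There are $b,C>0$ such that, for every small $\varepsilon>0$, there is a compact set $\mathcal C_\varepsilon\subset I$ with $|I\setminus\mathcal C_\varepsilon|\le C\varepsilon^b$ and the following property.

For each $\alpha\in\mathcal C_\varepsilon$ there is an invariant torus with modes $S$, real-analytic in $(\varphi,\theta)$, with
$$X=X_\alpha+O(\varepsilon^{1-\kappa}),\qquad \omega_j=\Omega_j(\alpha)+O(\varepsilon^{1-\kappa}),$$
$$[X-X_\alpha,\partial_\theta X_\alpha]=\varepsilon\,\Phi_\alpha\sum_{j\in S}a_j\cos(j\theta-\varphi_j)+O(\varepsilon^{2-\kappa}).$$
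The linearized equation for mirror-symmetric normal displacements along this torus is analytically reducible to constant coefficients. The reduced operator is the direct sum of a purely imaginary diagonal operator and a finite matrix of square zero.

**Theorem 2 (infinitely many frequencies).** For almost every $\alpha\in(0,\alpha_0)$ the following holds. Let $S_0$ be admissible (possibly empty), let $\mathcal J\subset\{2,3,\dots\}$ be infinite, and let $\delta>0$. Then there is an invariant torus with an **infinite** set of modes $S$, where $S_0\subset S\subset S_0\cup\mathcal J$, such that
$$\sup_{\varphi\in\mathbb T^S,\ |\operatorname{Im}\theta|\le\log(0.7/\alpha)}|X(\varphi,\theta)-X_\alpha(\theta)|\le\delta,\qquad |\omega_j-\Omega_j(\alpha)|\le\delta j\quad (j\in S).$$
On this torus, the patch modulo vertical translations is almost periodic and not quasi-periodic in time.

Every singleton is admissible. Thus the case $|S|=1$ of Theorem 1 gives periodic solutions for all the modes treated in [FHM], now analytic and reducible, with an arbitrarily small loss $\kappa$ in the remainder exponents. I have not removed the restriction $\{2,3\}\not\subset S$. In Theorem 2, the set $S$ depends on $\alpha$ and may be very sparse.

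### Method

As in Pöschel [P] and in [BGR], we apply a finite-dimensional KAM theorem infinitely many times, adding one mode each time. The Newton scheme corrects the torus and its Floquet frame together, in the spirit of the parametrization method [LGJV, LV]. The measure estimates follow degenerate KAM theory [R, BBM].

The new point is that the single parameter $\alpha$ controls infinitely many frequencies. The dipole is analytic in the wide annulus $\alpha/0.9\le|e^{i\theta}|\le0.9/\alpha$, and our scheme preserves most of this width. Consequently, on *every* torus that we construct, the interaction with the mirror patch shifts the $j$-th normal frequency by about $(2\alpha)^{2j}$, while all other corrections are $O((\alpha/0.7)^{2j})$. A saddle point estimate then shows that all sufficiently high modes are nondegenerate. No twist condition is needed.

## 2. The functional setting

### 2.1 Functions and kernels

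Let $S$ be finite and $\varphi\in\mathbb T^S$. For *widths* $s,\sigma>0$, put
$$\|f\|=\sum_{\ell,j}|f_{\ell,j}|\,e^{s|\ell|+\sigma|j|},$$
where $f_{\ell,j}$ are the Fourier coefficients of $f(\varphi,\theta)$. For vectors, we add the norms of the components. A *kernel* is an operator
$$Ah=\sum_{j\ne0}\sum_kA_{jk}(\varphi)h_k(\varphi)e^{ij\theta},\qquad \|A\|=\sum_{\ell,j,k}|A_{jk,\ell}|\,e^{s|\ell|+\sigma\max(|j|,|k|)}<\infty .$$
Note that its row $j=0$ vanishes. Write $\langle\cdot\rangle$ for the average. Then
$$\|Ah\|\le\|A\|\|h\|,\qquad \|AA'\|\le e^{-\sigma}\|A\|\|A'\|,\qquad |\langle(AA')_{jj}\rangle|\le e^{-2\sigma|j|}\|A\|\|A'\|.\tag{2.1}$$
The middle bound follows from $\max(|j|,|k|)\le\max(|j|,|n|)+\max(|n|,|k|)-|n|$. The column $k=0$ of $A$ does not contribute to $AA'$.

We allow complex $X$ and $\alpha$. Put
$$Z=X_1+iX_2,\quad W=X_1-iX_2,\quad w=e^{i\theta},\quad \tau=e^{i\eta},\quad X_\circ=(\cos\theta,\sin\theta).$$
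Green's formula gives
$$U_1-iU_2=\frac1{4\pi}\oint_{|\tau|=1}\Big[\frac{W(w)-W(\tau)}{Z(w)-Z(\tau)}+\log\big(1+\alpha Z(w)+\alpha W(\tau)\big)\Big]dZ(\tau).\tag{2.2}$$
Exchanging $Z$ and $W$ gives $U_1+iU_2$. Set
$$\Delta=\frac{Z(w)-Z(\tau)}{w-\tau},\qquad \tilde\Delta=\frac{W(w)-W(\tau)}{w^{-1}-\tau^{-1}} .$$
Then $2\pi G(X(\theta),X(\eta))=\log|w-\tau|+g$, where
$$g=\tfrac12\log(\Delta\tilde\Delta)-\tfrac12\log\big(1+\alpha Z(w)+\alpha W(\tau)\big)-\tfrac12\log\big(1+\alpha W(w)+\alpha Z(\tau)\big).\tag{2.3}$$
Write $g=\sum g_{jk}w^j\tau^{-k}$, and define the kernel $Q$ by $Q_{jk}=ij\,g_{jk}$.

**Lemma 2.1.** Let $e^\sigma\ge100$ and $0<\delta<\min(s,1)$. On the set $|\alpha|e^\sigma<0.9$, $\|X-X_\circ\|<10^{-3}$, the maps $U$ and $Q$ are holomorphic in $(\alpha,X)$, with values in the spaces of widths $(s-\delta,\sigma-\delta)$. Their norms are at most $C_{S,\sigma}\delta^{-|S|-3}$.

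*Proof.* If $|\operatorname{Im}\theta|,|\operatorname{Im}\eta|\le\sigma$ and $\operatorname{Im}\theta\cdot\operatorname{Im}\eta\le0$, then
$$|\Delta-1|\le8\sup|Z-w|,\qquad|\tilde\Delta-1|\le8\sup|W-w^{-1}|.\tag{2.4}$$
The first bound is clear when $|w-\tau|\ge1/4$. Otherwise the segment $[w,\tau]$ lies within $1/4$ of the unit circle, and Cauchy's estimate applies. The second bound is the same statement in the variables $1/w,1/\tau$.

If one of $\theta,\eta$ is real, the arguments of the last two logarithms in (2.3) lie within $0.95$ of $1$. Hence $U$ is bounded on the strip. Shifting one contour at a time gives $|g_{jk,\ell}|\le Ce^{-s|\ell|-\sigma\max(|j|,|k|)}$. Summing the coefficients proves the lemma. ∎

### 2.2 The invariance equation

Put $\mathcal D=\omega\cdot\partial_\varphi+m\partial_\theta$. We must solve
$$E:=\mathcal DX+ce_2-U(X)=0.$$
Let $\mathcal Gh(\theta)=\int G(X(\theta),X(\eta))h(\eta)\,d\eta$ and $\lambda_j=mj-\frac12\operatorname{sgn}j$. Let $\mathcal D_0$ be the Fourier multiplier $i(\omega\cdot\ell+\lambda_j)$. The Fourier coefficients of $\log|1-e^{i\theta}|$ are $-1/(2|j|)$ for $j\ne0$, so
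$$\mathcal L:=\mathcal D+\partial_\theta\mathcal G=\mathcal D_0+Q.$$

**Lemma 2.2.** Write $dU$ for the derivative of $U$ at $X$. For a vector field $Y$ and a scalar function $f$,
$$[(\mathcal D-dU)Y,X_\theta]=\mathcal L[Y,X_\theta]-[Y,E_\theta],\qquad(\mathcal D-dU)(fX_\theta)=(\mathcal Df)X_\theta+fE_\theta.\tag{2.5}$$

*Proof.* By holomorphy it suffices to treat real curves. Let $h=[Y,X_\theta]$. We have $[U,X_\theta]=-\partial_\theta(\psi\circ X)$. The variation of $\psi\circ X$ in the direction $Y$ is $\nabla\psi\cdot Y+\mathcal Gh=-[U,Y]+\mathcal Gh$. Differentiating the first identity therefore gives
$$[dU\,Y,X_\theta]=[U_\theta,Y]-\partial_\theta\mathcal Gh.$$
Since $[\mathcal DY,X_\theta]=\mathcal Dh-[Y,U_\theta+E_\theta]$, the first formula follows. The second follows from $dU(fX_\theta)=fU_\theta$, which expresses invariance under reparametrization. ∎

Put $Y_1=e_2$, $Y_j=\partial_{\varphi_j}X$ for $j\in S$, and $t_j=[Y_j,X_\theta]$. Since $U$ is invariant under vertical translations, (2.5) gives
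$$\mathcal Lt_j=[\partial_{\varphi_j}E,X_\theta]+[Y_j,E_\theta],\qquad j\in\{1\}\cup S,\tag{2.6}$$
with the convention $\partial_{\varphi_1}=0$.

We also use $\mathbf n=(\partial_\theta X_2,-\partial_\theta X_1)/(Z_\theta W_\theta)$. It satisfies $[\mathbf n,X_\theta]=1$, so every vector decomposes as $F=[F,X_\theta]\mathbf n+[\mathbf n,F]X_\theta$.

### 2.3 Normal forms and families

Parity always refers to $(\varphi,\theta)\mapsto(-\varphi,-\theta)$. Call $X$ *symmetric* if $X_1$ is even and $X_2$ is odd. In that case $[E,X_\theta]$ and $t_j$ are odd, $[\mathbf n,E]$ is even, and $\mathcal L$ reverses parity.

Let $B=\{0,\pm1\}\cup S\cup(-S)$. Put
$$\mathbf e_{\ell,\pm j}=e^{i\ell\cdot\varphi}e^{\pm i(j\theta-\varphi_j)}\quad(j\in S),\qquad \mathbf e_{\ell,j}=e^{i\ell\cdot\varphi}e^{ij\theta}\quad(|j|\notin S).$$
Let $V=\operatorname{span}\{\mathbf e_{0,j}:j\in B\}$, with even and odd parts $V_e,V_o$, and let $\Pi$ be the Fourier projection onto $V$. The space $V_o$ has the basis $\sin\theta$, $\sin(j\theta-\varphi_j)$ for $j\in S$.

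A *datum* is a tuple $\mathbf u=(X,\omega,m,c,K,z,M)$ in which:

* $X$ is symmetric, and $K$ is a parity-preserving kernel;
* $z=(z_j)_{j\notin B}$ satisfies $z_{-j}=-z_j$ and $\sum|z_j|e^{\sigma|j|}<\infty$;
* $M:V\to V$ is linear, with $MV_e\subset V_o$ and $MV_o=0$.

Data form a complex Banach space. A datum is *real* if $X,\omega,m,c,z$ are real and $K,M$ preserve real functions.

Extend $M$ to a kernel by letting it commute with multiplication by $e^{i\ell\cdot\varphi}$ and vanish on the modes $j\notin B$. Put $\mu_j=\lambda_j+z_j$ for $j\notin B$, and $\mu_j=0$ for $j\in B$. Define
$$\mathcal N_0\mathbf e_{\ell,j}=i(\omega\cdot\ell+\mu_j)\mathbf e_{\ell,j},\qquad\mathcal N=\mathcal N_0+M,\qquad\Phi=1+K.$$
Then $M$ commutes with $\mathcal N_0$, $M^2=0$, and $\Xi=\mathcal N-\mathcal D_0$ is a kernel. The reducibility error is
$$R:=\mathcal L\Phi-\Phi\mathcal N=\mathcal D_0K-K\mathcal D_0+Q\Phi-\Phi\Xi.\tag{2.7}$$
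It is a kernel in all smaller widths. When $\Phi$ is invertible, put $v_j=\Pi\Phi^{-1}t_j\in V_o$ for $j\in\{1\}\cup S$.

The entry of a kernel that sends $\mathbf e_{0,k}$ to $\mathbf e_{\ell,j}$ has *index* $(\ell,j,k)$. An index is *trivial* if $\ell=0$ and either $j=k$ or $j,k\in B$. Let $\Pi_0$ keep the entries of trivial index. The *divisors* of $\mathbf u$ are
$$\omega\cdot\ell+\mu_j-\mu_k\quad\big((\ell,j,k)\text{ nontrivial}\big),\qquad \omega\cdot\ell+mj\quad\big((\ell,j)\ne0\big).\tag{2.8}$$
The *order* of a divisor is the largest of $|\ell|,|j|,|k|$. A function of $\alpha$ is *flat* at a point if its Taylor series there is zero.

**Definition.** A *family with modes $S$* consists of widths $(s,\sigma)$, a compact interval $I\subset(0,\alpha_0)$ on which $0.7<\alpha e^\sigma<0.8$, a $C^\infty$ map $\mathbf u$ from $I$ to real data, and a compact set $\mathcal A\subset I$. At each $\alpha\in\mathcal A$ we require:

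* **(F1)** $\|X-X_\circ\|<10^{-3}$ and $\|\partial_\alpha X\|<1/\alpha$. The operator $\Phi$ has an inverse of the form $1+{}$kernel. The function $Z_\theta W_\theta$ has no zero in the open complex strip.
* **(F2)** $E$ and $R$ are flat at $\alpha$.
* **(F3)** No divisor vanishes, and the $v_j$ form a basis of $V_o$.
* **(F4)** The map $(\varphi,y)\mapsto D(\varphi)+ye_2$ is injective.
* **(F5)** The Taylor series at $\alpha$ of $1$, $m$ and $\omega_j$ $(j\in S)$ are linearly independent over $\mathbb R$.

Each $\alpha\in\mathcal A$ thus gives an invariant torus.

Let $T\subset\{2,3,\dots\}\setminus S$ be finite. A datum for $S$ becomes a datum for $S\cup T$, independent of the new angles, if we put $\omega_J=\mu_J$ for $J\in T$ and extend $M$ by zero. This changes neither $E$ nor $R$. We call $T$ *nondegenerate* at $\alpha_*\in\mathcal A$ if this enlarged datum satisfies (F5) at $\alpha_*$ and none of its divisors is flat at $\alpha_*$.

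## 3. The steady dipole

In this section $S=\emptyset$. Symmetry means $W(w)=Z(1/w)$. Write $Z=\sum Z_kw^k$.

**Proposition 3.1.** For small complex $\alpha$ there is a symmetric solution $(X_\alpha,m,c)$ of $E=0$ with $Z_0=0$ and $Z_1=1$. It is holomorphic in $\alpha$ and real for real $\alpha$. The functions $Z,W$ extend holomorphically to $1\le|w|\le0.9/|\alpha|$, and uniformly there
$$Z=w+O(\alpha^2),\qquad W=w^{-1}+O(\alpha),\qquad Z'W'\neq0.\tag{3.1}$$
Moreover,
$$Z_{-k}=\tfrac{(-1)^k}{k}\alpha^{k+1}+O_k(\alpha^{k+4})\quad(k\ge1),\qquad m=\tfrac12-\alpha^4-\tfrac34\alpha^6+O(\alpha^7).\tag{3.2}$$

*Proof.* **Existence.** Consider the norms $\sum(1+|k|)^p8^{|k|}|Z_k|$ for $p=0,1$. For $|\tau|=1$, the difference quotient in $w$ is bounded from the space $p=1$ to the Banach algebra $p=0$. By (2.2), $E$ is holomorphic between these spaces near the solution $(\alpha,X,m,c)=(0,X_\circ,\frac12,0)$.

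Consider a variation $(h\mathbf n+fX_\theta,\dot m,\dot c)$ of this solution, with $h$ even and $f$ odd. By (2.5), the normal component of the linearized equation is $\mathcal D_0h+\dot c\sin\theta$, where now $\lambda_j=(j-\operatorname{sgn}j)/2$. The tangential component is $\frac12f_\theta+\dot m$, plus a bounded linear function of $(h,\dot c)$.

This triangular operator is onto the vector fields with the parity of $E$, and its kernel has dimension two. The kernel is therefore spanned by dilation and horizontal translation, which our normalization removes. The circle with $m=\frac12$, $c=-\alpha/2$ has error $O(\alpha^2)$. So the implicit function theorem gives a solution with
$$Z=w+O(\alpha^2)\quad(1/8\le|w|\le8),\qquad c=-\alpha/2+O(\alpha^2).$$

The circulation around $\partial D$ equals $|D|$, that is, $m\int|X_\theta|^2d\theta=|D|$. Hence, first for real and then for complex $\alpha$,
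$$\frac12-m=\frac{\sum k(k-1)Z_k^2}{2\sum k^2Z_k^2}=O(\alpha^4).\tag{3.3}$$

**Continuation.** Let $C_+$ and $C_-$ be the restrictions of $\frac1{2\pi i}\oint\frac{W\,dZ}{Z-\zeta}$ to the inside and the outside of the curve. Let
$$H(\zeta)=\frac1{2\pi i}\oint\log(1+\alpha\zeta+\alpha W)\,dZ.$$
We have $\frac1{2\pi i}\oint W\,dZ=\sum kZ_k^2=1+O(\alpha^4)$. The moments $\oint WZ^n\,dZ$ for $n\ge1$ and $\oint W^n\,dZ$ for $n\ge2$ are $O((3/2)^n\alpha^2)$. Also $C_+=0$ for the circle. Therefore
$$\begin{aligned}C_+(\zeta)&=O(\alpha^2)&&(|\zeta|\le\tfrac12),\\ C_-(\zeta)&=-\zeta^{-1}+O(|\alpha|^2|\zeta|^{-2}+|\alpha|^4)&&(|\zeta|\ge2),\\ H(\zeta)&=\alpha(1+\alpha\zeta)^{-1}+O(\alpha^4)&&(|\alpha\zeta|\le0.95).\end{aligned}$$

By (2.2), the Plemelj relation $C_+(Z)-C_-(Z)=W$, and the symmetry $w\mapsto1/w$, the equation $E=0$ gives
$$2m\,wZ'=Z-C_+(W)-H(W)-2c,\qquad 2m\,wW'=C_-(Z)+H(Z)+2c.\tag{3.4}$$
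For $1<|w|\le5$, the point $Z(w)$ lies outside the curve and $W(w)$ lies inside. So (3.4) extends from the unit circle to this annulus.

We continue the solution of this holomorphic ODE along rays, starting from $|w|=4$. As long as $2\le|Z|\le0.95/|\alpha|$ and $|W|\le1/2$, the first equation reads $wZ'-Z=O(\alpha^2)$. It gives $Z=w(1+O(\alpha^2))$. The second equation then gives
$$wW'=-\frac1w-\frac{\alpha^2w}{1+\alpha w}+O(\alpha^2),$$
and so $W=1/w+O(\alpha)$. These bounds keep the solution in the stated region up to $|w|=0.9/|\alpha|$. It is single-valued by the identity theorem.

Since $Z_1=1$, Parseval's identity and the Cauchy–Schwarz inequality on each circle turn $wZ'-Z=O(\alpha^2)$ into $Z-w=O(\alpha^2)$. Also $Z'=1+O(\alpha^2)$. With $u=\alpha w$,
$$-w^2W'=\frac{1+u+u^2}{1+u}+O(\alpha),$$
which is nonzero for $|u|\le0.9$. This proves (3.1).

**Expansions.** On $|w|=1/(2|\alpha|)$, the second equation in (3.4) now reads
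$$wW'=-w^{-1}+\alpha(1+\alpha w)^{-1}+\text{const}+O(\alpha^4).$$
Its coefficient of $w^k$ gives the formula for $Z_{-k}$. By (3.1), $|Z_k|\le C|\alpha|^2|\alpha/0.9|^k$ for $k\ge2$, and $|Z_{-k}|\le C|\alpha||\alpha/0.9|^k$ for $k\ge1$. Now (3.3) gives the expansion of $m$. ∎

**Proposition 3.2.** The dipole is part of a datum with $E=R=0$, holomorphic in $\alpha$. It defines a family with $\mathcal A=I$ on every compact interval $I\subset(0,\alpha_0)$ on which $0.7<\alpha e^\sigma<0.8$. With $z_1:=\frac12-m$,
$$\begin{gathered}z_1=\alpha^4+\tfrac34\alpha^6+O(\alpha^7),\qquad z_2=\tfrac32\alpha^4+\tfrac34\alpha^6+O(\alpha^7),\\ z_j=\tfrac14\tbinom{2j}j\alpha^{2j}+O_j(\alpha^{2j+1})\quad(j\ge2).\end{gathered}\tag{3.5}$$

We call these the *steady families*. We write $\Phi_\alpha=\Phi$ and $\Omega_j=\mu_j$, so that (1.2) follows.

*Proof.* Let $|\alpha|e^\sigma\le0.85$. By (3.1), $\|X_\alpha-X_\circ\|\le C|\alpha|$. Cauchy's estimate gives $\|\partial_\alpha X_\alpha\|\le C$ when $|\alpha|e^\sigma\le0.8$.

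Suppose that one of $w,\tau$ is on the unit circle and the other is in the annulus $|\alpha|/0.9\le|\cdot|\le0.9/|\alpha|$. By (2.4) and (3.1),
$$g=g_1(w)+g_1(\tau)+O(\alpha),\qquad g_1(w)=-\tfrac12\log\big((1+\alpha w)(1+\alpha/w)\big).$$
Thus $\|Q\|\le C$, and $Q$ without its column $0$ has norm at most $C|\alpha|$. These constants do not depend on $\sigma$.

For nontrivial $(j,k)$ we have $|\lambda_j-\lambda_k|\ge1/4$. We solve $R=0$ with $\Pi_0K=0$, that is,
$$\Xi=\Pi_0(Q+QK),\qquad\mathcal D_0K-K\mathcal D_0=K\Xi-(1-\Pi_0)(Q+QK).\tag{3.6}$$
Because of the factor $e^{-\sigma}$ in (2.1), this is a contraction on a ball $\|K\|\le C'$ once $\sigma$ exceeds an absolute constant. For the same reason, $1+K$ is invertible. By uniqueness, the solution is independent of $\sigma$ and has the required parity and reality. It is holomorphic in $\alpha$.

Define $z_j$ by $\Xi_{jj}=iz_j$ for $|j|\ge2$, and put $M=(\mathcal D_0+\Xi)|_V$. The $z_j$ are uniformly small, so no divisor vanishes. By (2.6), $\Phi^{-1}t_1$ is a nonzero odd element of $\ker(\mathcal D_0+\Xi)\subset V$. It spans $V_o$, so $MV_o=0$. This proves (F1)–(F4). Condition (F5) holds because $m$ is analytic and nonconstant.

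It remains to expand $z_j$. By (3.6),
$$z_j=jg_{jj}+j\sum_{k\ne0}g_{jk}K_{kj}.\tag{3.7}$$
Taking $e^\sigma=0.8/|\alpha|$ in (2.1) shows that the last term is $O_j(\alpha^{2j+1})$.

To compute $g_{jj}$, use the torus $|w|=1/|\tau|=1/(4|\alpha|)$. There (3.1) gives
$$\log\Delta=-\frac{Z(\tau)-\tau}{w}+O(\alpha^3),\qquad\log\tilde\Delta=-\tau\big(W(w)-w^{-1}\big)+O(\alpha^3),$$
and the last logarithm in (2.3) equals $\alpha W(w)+\alpha Z(\tau)+O(\alpha^4)$. None of these main terms contains $w^j\tau^{-j}$. The remaining logarithm is $\log(1+\alpha w+\alpha/\tau)+O(\alpha^3)$. Hence
$$jg_{jj}=\tfrac14\tbinom{2j}j\alpha^{2j}+O_j(\alpha^{2j+3}).$$

For $j=2$ we need one more term, and we work with a fixed $\sigma$. There $Z=w-\alpha^2w^{-1}+\frac12\alpha^3w^{-2}+O(\alpha^4)$. Modulo functions of one variable,
$$\begin{aligned}g={}&\alpha^2\big[\cos(\theta+\eta)+\cos(\theta-\eta)\big]\\&-\alpha^3\big[\cos(2\theta-\eta)+\cos(\theta-2\eta)+\tfrac12\cos(2\theta+\eta)+\tfrac12\cos(\theta+2\eta)\big]+O(\alpha^4).\end{aligned}$$
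Up to $O(\alpha^4)$, the only nonzero entries $g_{2k}$, $g_{k2}$ with $k\ne0$ are
$$g_{21}=g_{12}=-\alpha^3/2,\qquad g_{2,-1}=g_{-1,2}=-\alpha^3/4.$$
Column $2$ of (3.6) gives $K_{k2}=kg_{k2}/(\lambda_2-\lambda_k)+O(\alpha^4)$ for $k\neq 2$, with errors summable in $k$. The last term of (3.7) is therefore $4(\frac14-\frac1{16})\alpha^6+O(\alpha^7)=\frac34\alpha^6+O(\alpha^7)$. ∎

**Lemma 3.3.** For a steady family, every admissible set $T$ is nondegenerate at every point.

*Proof.* All the functions involved are holomorphic in $|\alpha|<\alpha_0$, so a flat combination of them vanishes identically. We have $m=\frac12-z_1$ and $\mu_j=\frac{j-1}2-jz_1+z_j$.

Consider a nontrivial finite relation $k_0+\sum_{j\ge1}k_jz_j\equiv0$. Clearly $k_0=0$. Also $k_1\ne0$, since $z_2,z_3,\dots$ vanish to distinct orders at $0$. The coefficients of $\alpha^4$ and $\alpha^6$ in (3.5) give
$$k_1+\tfrac32k_2=0,\qquad\tfrac34k_1+\tfrac34k_2+5k_3=0.$$
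Thus $(k_1,k_2,k_3)=t(-60,40,3)$ with $t\ne0$.

A relation among $1$, $m$ and $\mu_j$ $(j\in T)$ has $k_2=0$ or $k_3=0$, so it is trivial. This proves (F5).

A divisor is a nontrivial combination in which the $k_j$, $j\ge1$, are integers, and $|k_j|\le2$ for every $j\ge2$ outside $T$. If it vanished identically, $t$ would be a nonzero integer. Then $|k_2|,|k_3|\ge3$, which forces $\{2,3\}\subset T$. ∎

## 4. The Newton step

Fix a set of $d$ modes, a reference pair $(\alpha_*,\mathbf u_*)$ satisfying (F1) in slightly larger widths, and a basis $(v_j^*)$ of $V_o$. Let $0<\varepsilon<1$, and choose scales $\varepsilon_j\in\{1,\varepsilon\}$ for $j\in\{1\}\cup S$.

Call a complex pair $(\alpha,\mathbf u)$ *controlled* if $\alpha$, $\mathbf u$, $X_\theta$ and $v_j/\varepsilon_j$ lie within a small fixed distance of their reference values. Then $\Phi^{\pm1}$, $\mathbf n$ and the inverse of the matrix $(v_j/\varepsilon_j)$ are uniformly bounded. The *error* of $\mathbf u$ is $\varepsilon^{-1}\|E\|+\|R\|$.

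Given exponents $\nu,C_0$ and a large number $L$, we write $F\lesssim\xi$ if $\|F\|\le L^C\xi$ with $C=C(d,\nu,C_0)$. Constants that depend on the reference datum are absorbed by taking $L$ large.

**Lemma 4.1.** Let $(\alpha,\mathbf u)$ be controlled, with error at most $\xi$ and with $\|Y_j\|\le\varepsilon_jL^{C_0}$. Suppose that all divisors of order at most $L$ have modulus at least $\frac12L^{-\nu}$, and that
$$\exp(-\delta L/100)\le\xi\le L^{-C_1},$$
where $C_1=C_1(d,\nu,C_0)$ is large enough. Then there is a datum $\mathbf u^+$, with widths reduced by $\delta$, such that
$$X^+-X\lesssim\varepsilon\xi,\quad\mathbf u^+-\mathbf u\lesssim\xi,\quad v_j^+-v_j\lesssim\varepsilon_j\xi,\quad E^+\lesssim\varepsilon\xi^2,\quad R^+\lesssim\xi^2.$$
The first bound also holds for first derivatives in $(\varphi,\theta)$. The construction is holomorphic in $(\alpha,\mathbf u)$ and preserves reality.

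*Proof.* We reduce the widths by $\delta/50$ at most fifty times. Since $\delta\ge1/L$, differentiation, Lemma 2.1 and Cauchy estimates cost only powers of $L$. Let $\Pi_L$ denote truncation at order $L$ in the basis being used. The operator $1-\Pi_L$ gains a factor $\xi$.

**Step 1: the normal component.** The function $\Phi^{-1}[E,X_\theta]$ is odd. Hence there are unique numbers $\beta_j$, $j\in\{1\}\cup S$, for which
$$k=\Phi^{-1}\Big([E,X_\theta]+\sum_j\beta_jt_j\Big)$$
satisfies $\Pi k=0$. They obey $\varepsilon_j\beta_j\lesssim\varepsilon\xi$, and so $k\lesssim\varepsilon\xi$.

On the range of $\Pi_L(1-\Pi)$ we have $\mathcal N^{-1}=\mathcal N_0^{-1}-\mathcal N_0^{-2}M$. Put
$$h=-\Phi\,\mathcal N^{-1}\Pi_Lk,\qquad F=E+\sum_j\beta_jY_j+(\mathcal D-dU)(h\mathbf n).$$
Then $h$ is even, and $h,F\lesssim\varepsilon\xi$. By (2.5) and (2.7),
$$[F,X_\theta]=\Phi(1-\Pi_L)k+R\Phi^{-1}h-h[\mathbf n,E_\theta]\lesssim\varepsilon\xi^2 .$$

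**Step 2: the tangential component.** Put $\dot m=-\langle[\mathbf n,F]\rangle$. Let $f$ be the odd solution of $\mathcal Df=-\Pi_L([\mathbf n,F]+\dot m)$ of order at most $L$. Then $\dot m\lesssim\varepsilon\xi$, and $Y=h\mathbf n+fX_\theta\lesssim\varepsilon\xi$ is symmetric.

Set $X^+=X+Y$, $m^+=m+\dot m$, $c^+=c+\beta_1$ and $\omega_j^+=\omega_j+\beta_j$. By (2.5),
$$\begin{aligned}E^+={}&[F,X_\theta]\,\mathbf n+\big((1-\Pi_L)[\mathbf n,F]\big)X_\theta+fE_\theta+(\mathcal D^+-\mathcal D)Y\\&-\big(U(X+Y)-U(X)-dU\,Y\big).\end{aligned}\tag{4.1}$$
Every term is $\lesssim\varepsilon\xi^2$, since $\beta_j\lesssim\xi$.

**Step 3: the Floquet frame.** Let $\mathcal N'$ be the normal form built from $(\omega^+,m^+,z,M)$. Its divisors of order at most $L$ have modulus at least $\frac14L^{-\nu}$. By (2.7), the kernel
$$P=\Phi^{-1}\mathcal L^+\Phi-\mathcal N'$$
satisfies $P\lesssim\xi$, and it reverses parity.

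Write $\operatorname{ad}$ for the commutator. The operators $\operatorname{ad}\mathcal N_0'$ and $\operatorname{ad}M$ commute, and $(\operatorname{ad}M)^3=0$. So a three-term Neumann series solves
$$(\operatorname{ad}\mathcal N')A=-\Pi_L(1-\Pi_0)P,$$
with a parity-preserving kernel $A\lesssim\xi$. For $\Phi^+=\Phi(1+A)$ and $\tilde{\mathcal N}=\mathcal N'+\Pi_0P$ we obtain
$$\tilde R:=\mathcal L^+\Phi^+-\Phi^+\tilde{\mathcal N}=\Phi\big((1-\Pi_L)(1-\Pi_0)P+PA-A\,\Pi_0P\big)\lesssim\xi^2.$$
Since $t_j\lesssim\varepsilon_j$ and $t_j^+-t_j\lesssim\varepsilon\xi$, we also have $v_j^+-v_j\lesssim\varepsilon_j\xi$.

**Step 4: restoring nilpotency.** By parity, $\Pi_0P$ consists of three parts: diagonal entries $i\dot z_j$ for $j\notin B$, with $\dot z_{-j}=-\dot z_j$; a block $M':V_e\to V_o$; and a block $M'':V_o\to V_e$. By (2.6),
$$M''v_j^+=\Pi\tilde{\mathcal N}(\Phi^+)^{-1}t_j^+=\Pi(\Phi^+)^{-1}\big(\mathcal L^+t_j^+-\tilde R(\Phi^+)^{-1}t_j^+\big)\lesssim\varepsilon_j\xi^2 .$$
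The vectors $v_j^+/\varepsilon_j$ form a basis of $V_o$ with bounded inverse matrix, so $M''\lesssim\xi^2$. Set $z^+=z+\dot z$ and $M^+=M+M'$. Then $R^+=\tilde R+\Phi^+M''\lesssim\xi^2$. ∎

## 5. Exciting new modes

Fix a family with modes $S$, a point $\alpha_*\in\mathcal A$ interior to $I$, and a nonempty set $T$ that is nondegenerate at $\alpha_*$. Regard $\mathbf u$ as a datum for $S\cup T$, and put
$$|f|_q=\max_{0\le p\le q}|f^{(p)}(\alpha_*)|.$$
Each divisor has the form $f=\omega\cdot\ell+nm+f_0$, where $n\in\mathbb Z$ and $f_0$ is a sum of at most two terms $\pm(z_j-\frac12)$ with $j\ge2$. Put $\operatorname{ht}f=1+|\ell|+|n|$.

**Lemma 5.1.** There are $q\ge1$ and $\gamma>0$ such that $|f|_q\ge\gamma\operatorname{ht}f$ for every divisor $f$.

*Proof.* Otherwise there are divisors $f_i$ with $|f_i|_i<\operatorname{ht}f_i/i$. Note that $|z_j|_q\to0$ as $j\to\infty$, for each $q$.

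If the heights are unbounded, a subsequence of $f_i/\operatorname{ht}f_i$ converges to a nontrivial flat combination of $\omega$ and $m$. This contradicts (F5).

So we may assume that $(\ell,n)$ is constant. If the indices $j,k$ in (2.8) are bounded, some fixed divisor is flat, which is excluded. If not, then along a subsequence they tend to infinity with the same sign, and $j-k=n$. Then $\omega\cdot\ell+nm$ is flat, and $(\ell,n)\ne0$ because the index is nontrivial. This again contradicts (F5). ∎

We also use the classical sublevel estimate [CCW, §2]. If $p\ge1$ and a real $C^p$ function satisfies $|f^{(p)}|\ge\gamma$ on an interval, then on that interval
$$|\{|f|<t\}|\le C_p(t/\gamma)^{1/p}.\tag{5.1}$$

**Proposition 5.2.** Let $a\in(0,\infty)^T$ and $0<\kappa<1/10$. There is $b>0$ such that the following holds for all small $\varepsilon$, with $r=\varepsilon^b$ and $I'=[\alpha_*-r,\alpha_*+r]$.

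There is a family $(I',\mathbf u',\mathcal A')$ with modes $S\cup T$ and widths independent of $\varepsilon$, such that $|I'\setminus\mathcal A'|\le C\varepsilon^{2b}$. On $\mathcal A'$ we have $\mathbf u'-\mathbf u=O(\varepsilon^{1-\kappa})$ and
$$X'=X+\varepsilon\Big(\Phi\sum_{J\in T}a_J\cos(J\theta-\varphi_J)\Big)\mathbf n+fX_\theta+O(\varepsilon^{2-\kappa}),\qquad f=O(\varepsilon^{1-\kappa}).\tag{5.2}$$
For a steady family, one may instead take $r>0$ small and independent of $\varepsilon$.

*Proof.* Increase $q$ in Lemma 5.1 so that the $q$-jets of $1,m,\omega$ at $\alpha_*$ are linearly independent. Put $d=|S\cup T|$ and $\nu=q(d+4)$. The exponent $b$ will depend only on $d,q,\kappa$.

**A holomorphic starting point.** For a steady family, take $\mathbf u_0=\mathbf u$. In general, take the Taylor polynomial of $\mathbf u$ at $\alpha_*$ of degree greater than $q+3/b$. By (F2), both errors $E,R$ of $\mathbf u_0$ are $O(\varepsilon^3)$ on the complex disc $|\alpha-\alpha_*|<2r$. Also $\mathbf u_0-\mathbf u=O(\varepsilon^3)$ in $C^q(I')$.

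Put $\xi_0=\varepsilon$ and
$$L_n=4^n\varepsilon^{-b},\qquad\rho_n=L_n^{-\nu-2},\qquad \xi_n=\varepsilon^{(1-\kappa/2)(3/2)^{n-1}}\quad(n\ge1).$$
We reduce the widths by $\delta$ at the outset, and by $\delta_n=2^{-n}\delta$ at step $n$. Here $\delta$ is so small that the final widths satisfy $s'>0$ and $\alpha e^{\sigma'}>0.7$ on $I$.

Given any exponent $C_2$, take $b<\kappa/(4C_2)$. For small $\varepsilon$ and all $n\ge0$, we then have
$$L_n^{C_2}\le2^{-n}\xi_n^{-\kappa/2},\qquad\exp(-\delta_nL_n/100)\le\xi_n.\tag{5.3}$$
We choose $C_2$ larger than the finitely many exponents, depending only on $d$ and $q$, that are needed below.

**The parameter sets.** Put $\mathcal A_{-1}=I'$. Given $\mathbf u_n$, let $\mathcal A_n$ be the set of $\alpha\in\mathcal A_{n-1}$ at which all divisors of $\mathbf u_n$ of order at most $L_n$ have modulus at least $L_n^{-\nu}$. Let $\mathcal O_n$ be the complex $\rho_n$-neighbourhood of $\mathcal A_n$.

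We construct $\mathbf u_{n+1}$, holomorphic on $\mathcal O_n$, with error at most $\xi_{n+1}$ and
$$\|\mathbf u_{n+1}-\mathbf u_n\|\le L_n^C\xi_n.\tag{5.4}$$
By (5.3), the bounds (5.4) for earlier steps and Cauchy's estimate, $\partial_\alpha\mathbf u_n$ is uniformly bounded on $\mathcal O_n$. The divisors of order at most $L_n$ therefore vary by $O(L_n\rho_n)$. So they have modulus at least $\frac12L_n^{-\nu}$ on $\mathcal O_n$.

**Step $n=0$.** The function $k=\sum_{J\in T} a_J\cos(J\theta-\varphi_J)$ lies in $\ker\mathcal N$. Put
$$h=\varepsilon\Phi k,\qquad F=E+(\mathcal D-dU)(h\mathbf n).$$
Then $F\lesssim\varepsilon$, and (2.5) gives $[F,X_\theta]\lesssim\varepsilon^2$. Carry out Step 2 of Lemma 4.1 with all $\beta_j=0$, and leave $K,z,M$ unchanged. This defines $\mathbf u_1$.

The increment is $\lesssim\varepsilon$. By (4.1) and (2.7), the new errors satisfy $E\lesssim\varepsilon^2$ and $R\lesssim\varepsilon$. So the error of $\mathbf u_1$ is at most $\xi_1$.

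For $J\in T$ we now have $Y_J\lesssim\varepsilon$ and $t_J-\partial_{\varphi_J}h\lesssim\varepsilon^2$. Hence
$$v_J/\varepsilon-a_J\sin(J\theta-\varphi_J)\lesssim\varepsilon.$$
At $\alpha_*$, the old vectors $\Phi^{-1}t_j$ lie in the kernel of the old normal form, by (2.6). By (F3), this kernel is contained in the old space $V$. Thus
$$\Phi^{-1}t_j=v_j\quad\text{at }\alpha_*,\qquad j\in\{1\}\cup S.\tag{5.5}$$
These vectors and the $a_J\sin(J\theta-\varphi_J)$ form a basis of the new $V_o$. So $\mathbf u_1$ is controlled, with $\varepsilon_J=\varepsilon$ for $J\in T$ and $\varepsilon_j=1$ otherwise. This step also fixes $C_0$, in terms of $d$ and $\nu$.

**Steps $n\ge1$.** Apply Lemma 4.1. By (5.3), the new error is at most $\xi_n^{3/2}=\xi_{n+1}$, and $\sum L_n^C\xi_n=O(\varepsilon^{1-\kappa})$. So the data stay controlled and the bounds on $Y_j$ persist. The corrections to $X$ after step $0$ add up to $O(\varepsilon^{2-\kappa})$. This gives (5.2) on $\mathcal A'=\bigcap\mathcal A_n$.

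**Smooth extension.** Choose smooth real cutoffs $\chi_n$, equal to $1$ near $\mathcal A_n$ and supported within $\rho_n/2$ of it, with $|\chi_n^{(p)}|\le C_p\rho_n^{-p}$. Put
$$\tilde{\mathbf u}_n=\mathbf u_0+\sum_{k<n}\chi_k(\mathbf u_{k+1}-\mathbf u_k).$$
This map equals $\mathbf u_n$ near $\mathcal A_{n-1}$. Since $\sum L_n^C\xi_n\rho_n^{-p}<\infty$ for every $p$, it converges in $C^\infty(I')$ to a map $\mathbf u'$. By (5.3), all $\tilde{\mathbf u}_n$ are within $O(\varepsilon^{1-\kappa})$ of $\mathbf u$ in $C^q(I')$.

**Measure.** Each divisor $f$ of $\mathbf u$ has $C^{q+1}(I)$ norm at most $C\operatorname{ht}f$. By Lemma 5.1, for small $r$ and $\varepsilon$, each divisor of $\tilde{\mathbf u}_n$ has a derivative of some order $0\le p\le q$ whose modulus is at least $\gamma/2$ throughout $I'$. There are $O(L_n^{d+2})$ divisors of order at most $L_n$. So (5.1) gives
$$|\mathcal A_{n-1}\setminus\mathcal A_n|\le CL_n^{d+2-\nu/q}=CL_n^{-2}.$$
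The sum over $n$ is $O(\varepsilon^{2b})$.

**Conditions (F1), (F2), (F3), (F5).** Conditions (F1) and (F5) follow from $C^q$ closeness. On $\mathcal A'$, the $p$-th derivatives of the errors of $\mathbf u_{n+1}$ are $O(\xi_{n+1}\rho_n^{-p})$. These bounds tend to zero, which gives (F2).

For all large $n$, a given divisor of $\mathbf u'$ has modulus at least $L_n^{-\nu}-CL_n\sum_{k\ge n}L_k^C\xi_k>0$ on $\mathcal A'$. The limit datum is controlled, so (F3) holds.

**Condition (F4).** All our curves lie within $10^{-3}$ of the unit circle, so it suffices to consider $|y|\le10^{-2}$. Represent a curve by its polar radius, viewed as an element of $C(\mathbb T)$. This is a smooth function of the analytic parametrization $X$. Its derivative in the direction $Y$ is an injective linear function of $[Y,X_\theta]$.

Write $p=((\varphi_j)_{j\in S},y)$ and $\phi=(\varphi_J)_{J\in T}$. By (5.2), the polar radius of $X'+ye_2$ is
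$$\mathcal R(p)+\varepsilon\,\mathcal R_1(p)\zeta(\phi)+O_{C^1}(\varepsilon^{3/2}),\qquad\zeta(\phi)=(a_J\cos\varphi_J,\ a_J\sin\varphi_J)_{J\in T}.$$
Here $\mathcal R$ is the radius for the old torus. The columns of $\mathcal R_1$ correspond to the normal displacements $\Phi\cos J\theta$ and $\Phi\sin J\theta$.

At $\alpha_*$, by (5.5) and (F3), the linear map $(d\mathcal R(p),\mathcal R_1(p))$ is injective for every $p$. Together with (F4), this shows that $\mathcal R$ is bi-Lipschitz. By compactness, both properties hold uniformly for $\alpha$ near $\alpha_*$.

Suppose that $(p,\phi)$ and $(p',\phi')$ give the same curve. First, $|p-p'|=O(\varepsilon)$. Taylor's formula then gives
$$|p-p'|+\varepsilon|\phi-\phi'|\le C\big(\varepsilon|p-p'|+\varepsilon^{3/2}|\phi-\phi'|\big).$$
For small $\varepsilon$, the two points coincide. ∎

## 6. All high modes of a family are nondegenerate

Consider pairs $(x,y)$ of bounded holomorphic functions on the annulus $1/5<|u|<2/3$, with the supremum norm. For small $(x,y)$, put
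$$P(u,v)=1+u+v+x(u)+y(v).$$
Let $\Gamma_j(x,y)$ be the coefficient of $u^jv^j$ in $-\log P$ on the torus $|u|=|v|=1/4$. Call the pair *real* if $y(v)=\overline{x(\bar v)}$.

**Lemma 6.1.** On a fixed ball about $0$,
$$\Gamma_j=j^{-3/2}\Lambda^j\gamma_j\qquad(j\ge1),$$
where $\Lambda$ and $\gamma_j$ are holomorphic in $(x,y)$ and bounded uniformly in $j$. For real pairs, $3\le\Lambda\le5$ and $\frac15\le\gamma_j\le\frac13$.

*Proof.* Near $u=-\frac12$, the equation $P=0$ defines a holomorphic function $v(u)$ close to $-1-u$. The function $uv(u)$ has a unique critical point $u_*$ near $-\frac12$. Put $\Lambda=1/(u_*v(u_*))$. It is holomorphic in $(x,y)$, and $\Lambda(0)=4$. For real pairs, the symmetry $(u,v)\mapsto(\bar v,\bar u)$ shows that $\Lambda$ and $\Gamma_j$ are real.

Integrating by parts in $v$ and moving the $u$-contour gives
$$j\Gamma_j=-\frac1{(2\pi i)^2}\oint_{|u|=|u_*|}\oint_{|v|=1/4}\frac{\partial_vP}{P}\,\frac{dv}{v^j}\,\frac{du}{u^{j+1}} .$$
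Write $u=u_*e^{it}$. The function $t\mapsto\log|uv(u)|$ is critical at $t=0$. For $x=y=0$ it equals $\frac12\log(\frac54-\cos t)-\log2$, whose second derivative at $0$ is $2$. So there are small $t_0,\varsigma>0$ such that, on a small ball:

* for $|t|\le t_0$, we have $|v(u)|<0.55$ and $|uv(u)|\ge|\Lambda|^{-1}e^{t^2/2}$;
* for $t_0\le|t|\le\pi$, we have $|1+u|\ge\frac12+2\varsigma$.

In the first range, move the $v$-contour to $|v|=0.6$. By the argument principle, it crosses only the simple pole $v(u)$, with residue $v(u)^{-j}$. In the second range, move it to $|v|=\frac12+\varsigma$. It crosses no pole.

If the ball is small enough, the integrals over the new contours are exponentially smaller than $|\Lambda|^j$. The residues contribute at most $|\Lambda|^j\int e^{-jt^2/2}dt\le C|\Lambda|^jj^{-1/2}$.

Thus the holomorphic functions $\gamma_j=j^{3/2}\Lambda^{-j}\Gamma_j$ are uniformly bounded. They are therefore uniformly Lipschitz on a smaller ball. Finally,
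$$\gamma_j(0)=\tfrac12\sqrt j\,4^{-j}\tbinom{2j}j\in\big[\tfrac14,\tfrac1{2\sqrt\pi}\big].$$
Shrinking the ball gives the stated bounds. ∎

**Lemma 6.2.** If the absolute constant $\alpha_0$ is small enough, then for every family and every $\alpha_*\in\mathcal A$:

* (a) $0<z_{j+1}(\alpha_*)<z_j(\alpha_*)/4$ for all large $j$;
* (b) for each $q$, $|z_j|_q=o(|z_j|_{q+1})$ as $j\to\infty$.

*Proof.* All estimates below hold at $\alpha_*$, together with any fixed number of $\alpha$-derivatives.

Average the $(j,j)$ entry of (2.7) over $\varphi$, for $j\notin B$. The commutator has zero average. So by (F2), as Taylor series,
$$iz_j(1+\langle K_{jj}\rangle)=\langle Q_{jj}\rangle+\langle(QK)_{jj}\rangle.$$
Here $\langle K_{jj}\rangle$ is exponentially small. Since $\alpha e^\sigma>0.7$ and $0.7^{-2}<2.1$, (2.1) shows that the last term is $O((2.1\alpha^2)^j)$.

The first and third terms of (2.3) are bounded for $1\le|w|,|\tau|^{-1}\le e^\sigma$, by (2.4) and (F1). Their contribution to $Q_{jj}$ is therefore also $O((2.1\alpha^2)^j)$.

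The second term of (2.3) contributes $\frac12\alpha^{2j}\Gamma_j(x,y)$ to $g_{jj}$, where
$$x(u)=\alpha Z(\varphi,u/\alpha)-u,\qquad y(v)=\alpha W(\varphi,\alpha/v)-v.$$
For real $\varphi$ this is a real pair, smooth in $\alpha$. By (F1) and Cauchy's estimate, $\|(x,y)\|\le\alpha$, and $\|\partial_\alpha(x,y)\|$ is bounded by an absolute constant.

Put $\varrho=\alpha^2\Lambda(x,y)$. For small $\alpha_0$, Lemma 6.1 gives
$$3\alpha^2\le\varrho\le5\alpha^2,\qquad1/\alpha\le\partial_\alpha\log\varrho\le3/\alpha,$$
and
$$z_j(1+\langle K_{jj}\rangle)=\tfrac12j^{-1/2}\langle\varrho^j\gamma_j\rangle+O\big((2.1\alpha^2)^j\big).$$
The derivatives of $\gamma_j$ are bounded uniformly in $j$, so
$$\partial_\alpha^p(\varrho^j\gamma_j)=\varrho^j\big(j^p(\partial_\alpha\log\varrho)^p\gamma_j+O_p(j^{p-1})\big).$$
The leading term is positive, so averaging over $\varphi$ causes no cancellation.

Let $\pi_j=j^{-1/2}\langle\varrho^j\rangle\ge j^{-1/2}(3\alpha^2)^j$. For each $p$ and all large $j$, the derivative $z_j^{(p)}$ lies between two positive constant multiples of $j^p\pi_j$. This proves (b). For large $j$ we also have $\pi_j/11\le z_j\le\pi_j/5$. Since $\pi_{j+1}\le5\alpha^2\pi_j$, (a) follows. ∎

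**Proposition 6.3.** For every family and every $\alpha_*\in\mathcal A$, the set $\{J\}$ is nondegenerate at $\alpha_*$ for all sufficiently large $J$.

*Proof.* We identify functions with their Taylor series at $\alpha_*$. On any finite-dimensional space $\mathcal V$ of such series, $|\cdot|_q$ is a norm for some $q$. For this $q$,
$$|F|_{q+1}\le C|F|_q\qquad(F\in\mathcal V).\tag{6.1}$$
By Lemma 6.2(b), $z_J\notin\operatorname{span}(1,m,\omega)$ for large $J$. Hence $1,m,\omega,\mu_J$ are linearly independent. This gives (F5), and shows that no divisor of the second type in (2.8) is flat.

Suppose that, along a sequence $J\to\infty$, some divisor of the first type is flat. It has the form
$$\omega\cdot\ell+n\mu_J+\sum_i\epsilon_i\mu_{j_i}.$$
Here $\ell\in\mathbb Z^S$, the sum has at most two terms, $\epsilon_i=\pm1$, and each $j_i\ge2$ lies outside $S\cup\{J\}$. We have $n\ne0$, since otherwise this is a divisor of the original family and is nonzero by (F3).

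Pass to a subsequence on which the number of terms and the signs are fixed, and each $j_i$ is either constant or tends to infinity. Let $\sum'$ run over the unbounded indices. Let $F_0$ be the sum of $\epsilon_iz_{j_i}$ over the constant ones. The relation becomes
$$F+nz_J+{\sum}'\epsilon_iz_{j_i}=0,\qquad F=\omega\cdot\ell+pm-\tfrac12p'+F_0,$$
where $p=nJ+\sum\epsilon_ij_i$ and $p'=n+\sum\epsilon_i$.

Apply (6.1) in $\mathcal V=\operatorname{span}(1,m,\omega,F_0)$:
$$|nz_J|_{q+1}\le|F|_{q+1}+o(1)\le C|F|_q+o(1)\le C|nz_J|_q+o(1).$$
By Lemma 6.2(b), $|nz_J|_{q+1}\to0$, and hence $|F|_q\to0$.

By (F5), $F$ ranges over a translate of a discrete subgroup of $\mathcal V$, and it determines $(\ell,p,p')$. So $F=0$ eventually, and $\ell,p,p',n$ are then constant. We are left with
$$nz_J+{\sum}'\epsilon_iz_{j_i}=0,\qquad nJ+{\sum}'\epsilon_ij_i=O(1).$$
Evaluate the first identity at $\alpha_*$ and use Lemma 6.2(a).

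* **No unbounded index.** Then $z_J=0$, which is false.
* **One unbounded index $j\ne J$.** Then $z_j=|n|z_J$ and $j=|n|J+O(1)$. If $|n|=1$, this contradicts strict monotonicity. If $|n|\ge2$, then $j>J$ and $z_j<z_J$, again a contradiction.
* **Two unbounded indices.** Then $F_0=0$, so $p=p'=0$. Thus $\epsilon_1=\epsilon_2$, $j_1+j_2=2J$ and $z_{j_1}+z_{j_2}=2z_J$. One of the indices is less than $J$, so the left side exceeds $4z_J$.

All cases are impossible. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** By Proposition 3.2 and Lemma 3.3, Proposition 5.2 applies at each point of $I$ to a steady family, with $T=S$ and with $r$ independent of $\varepsilon$. Finitely many of the intervals $I'$ cover $I$. Let $\mathcal C_\varepsilon$ be the union of the corresponding sets $\mathcal A'\cap I$. The measure bound and the expansions follow from Proposition 5.2.

By the computation in Lemma 2.2, a normal displacement $h$ along the solution obeys
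$$\partial_th+m\partial_\theta h+\partial_\theta\mathcal Gh=0.$$
Since $R=0$, the substitution $h=\Phi(\omega t)\sum_j k_j(t)\,\mathbf e_{0,j}(\omega t,\theta)$ turns this into
$$\dot k_j=-i\mu_jk_j\quad(j\notin B),\qquad \dot k_B=-Mk_B .$$
The $\mu_j$ are real and $M^2=0$. ∎

**Proof of Theorem 2.**

**A covering statement.** Fix a family, a finite nonempty set $T$, and $\delta'>0$. A *$\delta'$-child* is a family produced from it by Proposition 5.2, with new modes $T$, such that $\|\mathbf u'-\mathbf u\|<\delta'$ on $\mathcal A'$. Let $\mathcal A^T$ be the Borel set of points of $\mathcal A$ at which $T$ is nondegenerate.

We claim that the sets $\mathcal A'$ of countably many $\delta'$-children cover almost all of $\mathcal A^T$. Choose a countable collection that covers the largest possible measure. If the remainder had positive measure, it would contain a density point $\alpha_*$ interior to $I$. Proposition 5.2 at $\alpha_*$ gives $\delta'$-children that miss only $O(r^2)$ of $[\alpha_*-r,\alpha_*+r]$, with $r\to0$. Such a child covers a part of the remainder of positive measure, a contradiction.

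**The null set.** Start from countably many steady families that cover $(0,\alpha_0)$. Apply the claim to each of them, for every $T$ and every $\delta'=1/k$. Then apply it to all the chosen children, and so on. This produces countably many families. Discard the union of the countably many exceptional null sets, and fix any remaining $\alpha$.

**A sequence of tori.** By Lemma 3.3, we can first add the modes $S_0$. By Proposition 6.3, we can then add one arbitrarily large mode $J\in\mathcal J$ at a time. We obtain invariant tori $(X^{(n)},\omega^{(n)},m^{(n)},c^{(n)})$, all at this same $\alpha$, with strictly increasing mode sets $S_n$. At each stage, the size of the next change can be chosen as small as we like.

Measure the distance between two patches by the Hausdorff distance of their boundaries, minimized over vertical translations. By (F4) and compactness, the patches $D^{(n)}(\varphi)$ and $D^{(n)}(\varphi')$ are at distance at least some $d_n>0$ whenever $\max_{j\in S_n}|\varphi_j-\varphi'_j|\ge1/n$. By (F3), $\omega^{(n)}\cdot\ell\neq0$ for $\ell\ne0$.

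We measure changes of $X$ in the norm with $s=0$ and $\sigma=\log(0.7/\alpha)$, which all the norms used above dominate. We may assume that $\delta$ is small. Choose the successive changes so that:

1. the changes in $X,\omega,m,c$ add up to less than $\delta/4$;
2. the changes in $X$ after stage $n$ add up to less than $d_n/3$;
3. for $0<|\ell|\le n$, the changes in $\omega\cdot\ell$ after stage $n$ add up to less than $\frac12|\omega^{(n)}\cdot\ell|$.

Also choose each new $J$ so large that $|z_J|<\delta/4$, both for the current torus and for the steady dipole.

**The limit.** Put $S=\bigcup S_n$. The $X^{(n)}$ converge uniformly to a continuous family $X$ on $\mathbb T^S$, holomorphic in $\theta$ on the stated strip. The numbers $\omega_j^{(n)},m^{(n)},c^{(n)}$ also converge. The two estimates of the theorem follow from condition 1 and the choice of $J$.

For each $\varphi$, the solutions $X^{(n)}(\varphi+\omega^{(n)}t,\theta+m^{(n)}t)+c^{(n)}t\,e_2$ converge locally uniformly in $t$. Indeed, the tails $X^{(n)}-X^{(N)}$ are uniformly small, and $X^{(N)}$ depends on only finitely many angles. By Lemma 2.1 and the invariance of $U$ under vertical translations and shifts of $\theta$, the limit solves (1.1).

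Condition 3 makes $\omega$ rationally independent. Condition 2 shows that distinct points of $\mathbb T^S$ give patches at positive distance. So we have an invariant torus with modes $S$.

The shape of the patch is a uniform limit of the quasi-periodic functions $t\mapsto D^{(N)}(\varphi+\omega t)$, so it is almost periodic. The compact space $\mathbb T^S$ embeds in the space of shapes, so each $e^{i\omega_jt}$ is a continuous function of the shape. If the shape were quasi-periodic with frequency vector $\tilde\omega\in\mathbb R^N$, every $\omega_j$ would lie in $\tilde\omega\cdot\mathbb Z^N$. This is impossible for infinitely many rationally independent numbers. ∎

## References

[BBM] D. Bambusi, M. Berti, E. Magistrelli, *Degenerate KAM theory for partial differential equations*, J. Differential Equations 250 (2011).

[BGR] J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.

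[BHM] M. Berti, Z. Hassainia, N. Masmoudi, *Time quasi-periodic vortex patches of Euler equation in the plane*, Invent. Math. 233 (2023).

[BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.

[CCW] A. Carbery, M. Christ, J. Wright, *Multidimensional van der Corput and sublevel set estimates*, J. Amer. Math. Soc. 12 (1999).

[FHM] L. Franzoi, T. Hmidi, R. Montalto, *Time-periodic vortices near translating symmetric dipole patches*, arXiv:2607.07613.

[FM] L. Franzoi, R. Montalto, *Time almost-periodic solutions of the incompressible Euler equations*, arXiv:2312.10514.

[G] C. García, *Survey on periodic vortex patches*, arXiv:2607.12577.

[H] G. Huang, *Infinite-dimensional invariant tori for generalized Benjamin–Ono equations on the circle*, arXiv:2612.03140.

[HHR] Z. Hassainia, T. Hmidi, E. Roulley, *Invariant KAM tori around annular vortex patches for 2D Euler equations*, arXiv:2302.01311.

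[HM] T. Hmidi, J. Mateu, *Existence of corotating and counter-rotating vortex pairs for active scalar equations*, Comm. Math. Phys. 350 (2017).

[HR] Z. Hassainia, E. Roulley, *Boundary effects on the emergence of quasi-periodic solutions for Euler equations*, arXiv:2202.10053.

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[LV] A. Luque, J. Villanueva, *A KAM theorem without action-angle variables for elliptic lower dimensional tori*, Nonlinearity 24 (2011).

[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[P] J. Pöschel, *On the construction of almost periodic solutions for a nonlinear Schrödinger equation*, Ergodic Theory Dynam. Systems 22 (2002).

[R] H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001).

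[WY] Y. Wu, X. Yuan, *Infinite-dimensional invariant tori for the perturbed modified KdV equation*, arXiv:2611.24652.
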